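# Shimura subvarieties and the cohomology of noncompact ball quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which cohomology classes on a noncompact congruence quotient of the complex $n$-ball come from algebraic cycles, and which come from Shimura subvarieties. For quotients of minimal level, such as the ball quotient model of the moduli space of cubic threefolds, we prove the Tate conjecture for almost all $\ell$ in every codimension $r<n/2$ with $5r\le 2n+3$. If only one prime ramifies in the underlying quadratic field, Shimura subvarieties span the Tate classes in this range. The bound is optimal: there are Eisenstein ball quotients on which they fail to span when $5r=2n+4$. At arbitrary level we prove the Hodge and Tate conjectures for $3r\le n$.

## 1. Introduction

Many classical moduli spaces are birational to noncompact ball quotients. An arithmetic quotient of this kind is given by an imaginary quadratic field $E$, a hermitian space $V$ over $E$ of signature $(n,1)$, and a compact open subgroup $K\subset G(\mathbb A_f)$, where $G=\mathrm U(V)$. We assume $n\ge3$ and put $\Gamma=G(\mathbb Q)\cap K$ and $X=\mathcal B/\Gamma$. We write $X^*$ and $\overline X$ for the Baily–Borel and toroidal compactifications. For $k<n$ one has $IH^k(X^*)=H^k(X)$. A positive definite $E$-subspace of $V$ of dimension $r$ cuts out a sub-ball, whose image in $X$ we call a *Shimura subvariety* of codimension $r$.

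Casalaina-Martin, Grushevsky, Hulek and Laza [CGHL] computed $IH^\bullet(X^*)$ and $H^\bullet(\overline X)$ for the ten-dimensional quotient attached to cubic threefolds by Allcock–Carlson–Toledo. They asked whether this cohomology is generated by Shimura subvarieties, and they suggested Arthur's classification as a second way to study it. We use that classification to take up the question in all dimensions. The answer depends on the level.

We say that $K$, or $X$, has **minimal level** if $K=\prod_pK_p$ and:

- for $p$ split in $E$, the group $K_p$ contains an Iwahori subgroup;
- for $p$ inert, $K_p$ is hyperspecial;
- for $p$ ramified, $G(\mathbb Q_p)$ is quasi-split and $K_p$ is a special maximal compact subgroup.

In the notation of [CGHL, Chapter 7], examples are the isometry groups of the Eisenstein lattices $\mathcal E_1+2\mathcal E_4+\mathcal H$ (cubic threefolds) and $k\mathcal E_4+\mathcal H$. Others are the Picard modular groups $\mathrm U(n,1;\mathcal O_E)$, for $n$ even and $E$ of odd discriminant. Each example has infinitely many covers of minimal level.

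**Theorem 1.1.** *Let $X$ have minimal level, and suppose that $2r<n$ and $5r\le 2n+3$. For all but finitely many primes $\ell$ the following hold.*

1. *The $\ell$-adic Tate conjecture is true for $\overline X$ in codimensions $r$ and $n-r$.*
2. *If only one prime ramifies in $E$, then the Tate classes in $IH^{2r}(X^*)$ are spanned by Shimura subvarieties. In particular, every algebraic cycle of codimension $r$ on $X$ is homologous to a rational combination of Shimura subvarieties.*

The bound in (2) cannot be raised, even by one.

**Theorem 1.2.** *Let $n\equiv33\pmod{60}$ and $5r=2n+4$. Let $X$ be the ball quotient of the Eisenstein lattice $\frac{n-1}4\mathcal E_4+\mathcal H$. Then $IH^{2r}(X^*,\mathbb Q)$ contains Hodge classes which are Tate classes for every $\ell$, but which are not combinations of Shimura subvarieties.*

With no condition on the level we obtain a smaller range.

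**Theorem 1.3.** *Let $K$ be arbitrary and $3r\le n$. Then $H^{r,r}(\overline X)$ and $H^{n-r,n-r}(\overline X)$ are spanned by algebraic classes. Hence the Hodge conjecture, and the Tate conjecture for every $\ell$, hold for $\overline X$ in codimensions $r$ and $n-r$.*

**Convention 1.4.** Cohomology has complex or $\overline{\mathbb Q}_\ell$-coefficients unless indicated, and we identify these two fields. A class is *algebraic*, respectively *special*, if it is a linear combination of classes of subvarieties, respectively of Shimura subvarieties. A Tate class is an element of $H^{2r}(r)$ fixed by an open subgroup of the Galois group. If $K$ is not neat, we work with invariants on a neat normal cover.

**Remark 1.5.** Theorem 1.1 covers every codimension other than $n/2$ when $n\le12$ or $n=14,16$. It thus gives the Tate conjecture in all codimensions for $n=3,5,7,9,11$. We say nothing about the middle degree. We do not prove the Hodge conjecture for $n/3<r<2n/3$, and we do not know whether the classes of Theorem 1.2 are algebraic.

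The closest earlier work is by Bergeron, Millson and Mœglin [BMM], who proved the Hodge and Tate conjectures for $3r\le n$ on compact ball quotients defined by hermitian forms. They also observed that at general level Shimura subvarieties need not span, even for $r=1$. Theorem 1.3 is the noncompact counterpart of their theorem. Noncompact orthogonal Shimura varieties were treated in low degree by Bergeron, Li, Millson and Mœglin [BLMM], and Picard modular surfaces by Blasius and Rogawski [BR]. We follow the strategy of [BMM, BLMM]: an Arthur parameter gives a pole of an $L$-function, the pole gives a theta lift, and the theory of Kudla and Millson [KM] gives cycles.

This strategy meets two obstructions beyond $n/3$. First, a central $L$-value may vanish and cancel the pole. Our main observation is that at minimal level, and for $5r\le2n+3$, every parameter producing such a central value violates Arthur's sign condition. The sign computation is in the style of Chenevier and Lannes [CL]. Second, some classes of type $(r,r)$ belong to motives of rank greater than one. We show that these contain no Tate classes, using Eichler–Shimura relations in the manner of Nekovář [Nek].

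Chapter 2 collects the results we use. Chapter 3 produces cycles from theta lifts, for both cuspidal and residual classes. Chapters 4 and 5 remove the two obstructions. Theorems 1.1 and 1.3 are proved in Chapter 6, and Theorem 1.2 in Chapter 7. The local computations are in the Appendix.

## 2. Preliminaries

### 2.1. Notation and conventions

Put $m=n+1$ and $X_K=G(\mathbb Q)\backslash\mathcal B\times G(\mathbb A_f)/K$. This is a finite union of ball quotients, one of which is $X$. Let $H^k=\varinjlim_KH^k(X_K)$, and let $\lambda\in H^2$ be the class of the Hodge line bundle. For $k<n$ we have
$$H^k=\bigoplus_{\pi\subset L^2_{\rm disc}}H^k(\mathfrak g,K_\infty;\pi_\infty)\otimes\pi_f,\tag{2.1}$$
compatibly with Hodge structures [Zu, BC, HZ].

The representations $\pi_\infty$ with cohomology are the modules $A(a,b)$ with $a+b\le n$. The module $A(a,b)$ contributes one dimension in each bidegree $(a+j,b+j)$ with $0\le j\le n-a-b$ [BW, VI.4].

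From now on $1\le r<n/2$ and
$$d=n+1-2r\ge2 .$$
The inequality $5r\le2n+3$ then reads $r\le2d+1$. We say that $\pi\subset L^2_{\rm disc}$ has **type $r$** if $\pi_\infty=A(r,r)$, and we write $H(\pi)\cong\pi_f$ for its contribution to $H^{2r}$. We say that $\pi$ has minimal level if $\pi_f^K\ne0$ for some $K$ of minimal level.

A **twist** of $\pi$ is a representation $\pi\otimes(\nu\circ\det)$, where $\nu$ is an automorphic character of $\mathrm U(1)$ with $\nu_\infty=1$. Twisting multiplies cohomology classes by a locally constant function, so it preserves algebraic and special classes.

### 2.2. Arthur parameters

An automorphic representation occurring in (2.1) has a parameter
$$\psi=\boxplus_i\,\mu_i[d_i],\qquad \sum n_id_i=m,$$
which is determined by $\pi_f$. Here $\mu_i$ is a conjugate self-dual cuspidal representation of $\mathrm{GL}_{n_i}(\mathbb A_E)$. It is conjugate orthogonal if $d_i\equiv m\pmod 2$ and conjugate symplectic otherwise, and its local parameters $\mu_{i,v}$ have the same parity.

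The parameter $\mu_{i,\infty}$ is a sum of characters $(z/\bar z)^w$, and we call the numbers $w$ the *weights* of $\mu_i$. Each weight defines a **string** of length $d_i$,
$$\{w+\tfrac{d_i-1}2,\ w+\tfrac{d_i-3}2,\ \dots,\ w-\tfrac{d_i-1}2\}.$$
The strings partition $\{\frac n2,\frac n2-1,\dots,-\frac n2\}$. For a string $J$, let $a_J$ and $b_J$ be the numbers of elements above and below it.

**Theorem 2.1** (Multiplicity formula; Mok [Mok], Chen–Zou [CZ1, CZ2]). *There are local packets $\Pi_{\psi_v}$, whose members carry signs $\eta_v(i)$. The discrete spectrum with parameter $\psi$ is the multiplicity-free sum of those $\otimes_v\pi_v$, with $\pi_v\in\Pi_{\psi_v}$, for which*
$$\prod_v\eta_v(i)=\prod_{j\ne i}\epsilon(\tfrac12,\mu_i\times\mu_j^\vee)^{\min(d_i,d_j)}\quad\text{for all }i.\tag{2.2}$$
*The product of these conditions over all $i$ always holds. Moreover:*

1. *We have $\eta_p(i)=1$ if $p$ is split, or if $\mu_{i,p}\cong\tau\oplus{}^c\tau^\vee$ for some $\tau$.*
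2. *If $G(\mathbb Q_p)$ is quasi-split, then $\Pi_{\psi_p}$ is Mok's packet. It contains the $L$-packet of the associated Langlands parameter $\phi_{\psi_p}$.*
3. *The packet $\Pi_{\psi_\infty}$ consists of the modules $A(a_I,b_I)$, one for each string $I$. For the member attached to $I$,*
$$\eta_\infty(i)=\pm\,\kappa^{n_id_i}\prod_J(-1)^{d_ia_J+d_i(d_i-1)/2}.\tag{2.3}$$
*Here $J$ runs over the strings of $\mu_i[d_i]$, the sign in front is $-$ exactly when $I$ is one of them, and $\kappa=\pm1$ is a fixed normalization.*

**Remark 2.2.** Chen and Zou treat all parameters for unitary groups of rational rank at most one, which is our case. They define the packets by a stable range theta lift to a quasi-split group. The splitting characters can be chosen so that the lifted real parameter is regular. The lift is then given by [Li, Cos] and the lifted packet by [AMR], which yields the Adams–Johnson packet in (3). We write its signs as in [MR]. These results rest on the endoscopic classification for quasi-split groups. For the auxiliary statements on which that classification depends, see [AGIKMS] and the recent preprint [HD].

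If $\pi$ has type $r$, then $\psi$ has a string of length $d$ centred at $0$, with $r$ elements on each side. We call the summand $\mu[d]$ containing this string the **central summand**.

By (2.3), moving $I$ to another string of the same summand changes no sign, while moving it to a different summand changes two. Hence:

> (2.4) If $\pi$ has type $r$, then $A(a_I,b_I)\otimes\pi_f$ is discrete automorphic exactly when $I$ is a string of the central summand.

In particular $\pi_f$ occurs exactly once in $H^{r,r}$.

### 2.3. Theta lifts

Let $W$ be a skew-hermitian space of even dimension. We use the Weil representation of $\mathrm U(W)\times G$ with trivial splitting character on $G$, and write $\theta(g,h;\varphi)$ for the theta kernel. If $\dim W<n$, the kernel is square integrable in $h$, by Weil's convergence criterion [We] applied to $W\oplus(-W)$.

We say that $\pi\subset L^2_{\rm disc}$ is a **theta lift from $W$** if
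$$B(\varphi,\phi)(g)=\int_{G(\mathbb Q)\backslash G(\mathbb A)}\theta(g,h;\varphi)\,\overline{\phi(h)}\,dh$$
is nonzero for some $\varphi$, some $\phi\in\pi$ and some $g$. We use the same term for other hermitian spaces in place of $V$.

The proper rational parabolic subgroup $P\subset G$ has Levi factor $E^\times\times\mathrm U(V_0)$, with $V_0$ positive definite of dimension $n-1$. We need four known results.

**(T1)** (Yamana [Ya, §§9–10], using Ichino [Ich].) Let $\sigma$ be a cuspidal representation of a unitary group in $m'>2r$ variables. If its complete standard $L$-function has a pole at $s=\frac{m'+1}2-r$, then $\sigma$ is a theta lift from a space of dimension $2r$. The converse holds if $\sigma$ is not a lift from any smaller space. The local factors are those of the Langlands parameters, and they have no zeros.

**(T2)** (Jiang–Wu [JW, §3].) Let $\sigma$ be an automorphic representation of $\mathrm U(V_0)$. If the Eisenstein series attached to $|\cdot|_E^s\otimes\sigma$ has a pole at $s=\frac n2-r>0$, then $\sigma$ is a theta lift from a space of even dimension at most $2r$.

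**(T3)** (Rallis' tower property [Ra, Wu].) The first nonzero lift of a cuspidal representation in a Witt tower is cuspidal. If $f$ is a cusp form on $\mathrm U(W)$, the constant term along $P$ of its lift to $G$ is $|\cdot|_E^{\dim W/2}$ times a lift of $f$ to $\mathrm U(V_0)$. All lifts of $f$ to $\mathrm U(V_0)$ arise in this way.

**(T4)** (Kudla–Millson [KM]; see also [BMM].) Let $W$ have signature $(r,r)$. The Kudla–Millson Schwartz form $\varphi_{r,r}=\varphi_{1,1}^{\wedge r}$ gives closed $(r,r)$-forms
$$\Theta(g,\varphi_f)=\theta(g,\,\cdot\,;\varphi_{r,r}\otimes\varphi_f).$$
If $W$ is split, their classes form a holomorphic hermitian modular form of weight $m$. Its Fourier coefficient at $T\ge0$ is $\pm\lambda^{r-\operatorname{rk}T}[Z(T,\varphi_f)]$. Here $Z(T,\varphi_f)$ is the sum, weighted by $\varphi_f$, of the Shimura subvarieties cut out by $r$-tuples with Gram matrix $T$.

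**Remark 2.3.** The factors $\lambda$ in (T4) are harmless. Take $r=1$ and $\varphi_f(0)\ne0$. Modulo special classes the modular form is constant, hence zero, so $\lambda$ is special. Applying this on each Shimura subvariety shows that all the Fourier coefficients in (T4) are special.

## 3. Cycles from theta lifts

### 3.1. The cohomology of a theta lift

**Proposition 3.1.** *Let $\pi$ have type $r$ and be a theta lift from a space $W$ of dimension $2r$. Then $H(\pi)$ consists of algebraic classes. If $W$ is split, it consists of special classes.*

The proof reduces to divisors, which we treat first.

**Lemma 3.2.** *Every class in $H^{1,1}$ is algebraic.*

*Proof.* If $\pi_f$ occurs in $H^{1,1}$, its parameter has a string of length $n\pm1$ centred at $0$, and all other strings have length one. Let $\tau\in\operatorname{Aut}(\mathbb C)$. By Clozel's theorem [Cl, Théorème 3.13] and strong multiplicity one, the parameter of ${}^\tau\pi_f$ has the same strings, up to reflection in $0$.

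A string of length one contributes only to degree $n\ge3$. So ${}^\tau\pi_f$ occurs in $H^2$ only in bidegree $(1,1)$, and $H^{1,1}$ is defined over $\mathbb Q$. Since $H^2(X_K)$ is pure, it is a quotient of $H^2(\overline X_K)$. The Lefschetz $(1,1)$ theorem now applies. ∎

*Proof of Proposition 3.1.* Let $\Lambda$ be the $K_\infty$-type of $A(r,r)$ that carries its cohomology. It has highest weight $(1^r,0^{n-2r},(-1)^r)$ for $\mathrm U(n)$ and is trivial on $\mathrm U(1)$.

Since $\Lambda$ generates $\pi_\infty$, we have $B(\varphi,\phi)\ne0$ for some $\Lambda$-isotypic $\phi$ and some $\varphi=\varphi_\infty\otimes\varphi_f$, with $\varphi_\infty$ a $\Lambda$-isotypic vector of the Fock model. By Lemma A.1, the space $W$ has signature $(r,r)$, and $\varphi_\infty$ lies in the $\mathfrak u(W)$-module generated by $\varphi_{r,r}(\Lambda)$. The algebra $\mathfrak u(W)$ acts on $B(\varphi,\phi)$ by differentiation, so we may take $\varphi_\infty\in\varphi_{r,r}(\Lambda)$.

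By real approximation, $B(\varphi,\phi)$ is nonzero at a point of $\mathrm U(W)(\mathbb A_f)$. After changing $\varphi_f$, it is nonzero at $1$. The closed $L^2$-form $\Theta(1,\varphi_f)$ is therefore not orthogonal to the harmonic forms of $\pi$.

The classes $[\Theta(1,\varphi_f)]$ span a $G(\mathbb A_f)$-submodule of the semisimple module $H^{r,r}$. We have shown that it projects nontrivially to $H(\pi)$. Since $\pi_f$ occurs only once in $H^{r,r}$, this submodule contains $H(\pi)$.

Write $W$ as an orthogonal sum of $r$ planes of signature $(1,1)$. Then $\Theta(1,\varphi_f)$ is a finite sum of wedge products of $r$ theta forms of bidegree $(1,1)$. Its class is algebraic by Lemma 3.2. If $W$ is split, its class is special by (T4) and Remark 2.3. These cycles may lie on a finite cover, but both properties are preserved by pushing forward. ∎

### 3.2. Existence of theta lifts

**Proposition 3.3.** *Let $\pi$ have type $r$, and assume one of the following:*

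- *(a) $\pi$ is residual;*
- *(b) the central summand is $\chi[d]$ for a character $\chi$, and all other strings are shorter than $d$;*
- *(c) $\pi$ has minimal level, the central summand is $\chi[d]$ for a character $\chi$, and every string longer than $d$ has length $\equiv d\pmod2$.*

*Then some twist of $\pi$ is a theta lift from a space $W$ of dimension $2r$. If $\pi$ has minimal level and only one prime ramifies in $E$, then $W$ can be taken split.*

*Proof.* By multiplicity one, $\pi$ is either residual or cuspidal.

*The residual case.* The representation $\pi$ arises from a pole at some $s_1>0$ of the Eisenstein series attached to $\chi|\cdot|_E^s\otimes\sigma$, with $\chi$ conjugate self-dual. The constant term embeds $\pi$ in
$$\mathcal I=\operatorname{Ind}_P^G(\chi|\cdot|_E^{-s_1}\otimes\sigma).$$
The Langlands data of $A(r,r)$ [BW, VI.4] give $s_1=\frac n2-r$ and $\chi_\infty=1$. They also show that $\sigma_\infty$ has highest weight $(1^r,0^{n-1-2r},(-1)^r)$. As $\chi_\infty=1$, the character $\chi$ is trivial on $\mathbb A^\times$, so $\chi(z)=\nu(z/\bar z)$ for some $\nu$. After twisting we may assume $\chi=1$.

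By (T2) and Lemma A.1, $\sigma$ is a theta lift from a space $W$ of dimension $2r$, and from no smaller space. By (T3), its lift to $\mathrm U(W)$ is a nonzero space of cusp forms. Integrate the theta kernel of $\mathrm U(W)\times G$ against the complex conjugates of these cusp forms. This gives a space $\mathcal V$ of square integrable automorphic forms on $G$, which is in particular semisimple.

Take the constant term along $P$ and project it to $\sigma$. By (T3), this is a nonzero map $\mathcal V\to\mathcal I$. The exponents agree because $\delta_P^{1/2}=|\cdot|_E^{n/2}$. So some irreducible summand of $\mathcal V$ embeds in $\mathcal I$.

Every local component of $\mathcal I$ has a unique irreducible submodule. At infinity this is the Langlands classification, and at finite places it is Lemma A.2. The summand is therefore isomorphic to $\pi$, and equal to $\pi$ by multiplicity one. Thus $\pi\subset\mathcal V$, and $\pi$ is a theta lift from $W$.

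*The cuspidal case.* The character $\chi$ is conjugate orthogonal of weight zero, so after twisting we may again assume $\chi=1$. By (T1), it suffices to show that $L(s,\pi)$ has a pole at $s_0=\frac{d+1}2$. Outside a finite set $S$ of places,
$$L^S(s,\pi)=\prod_i\ \prod_{t}L^S(s+t,\mu_i),\qquad t=-\tfrac{d_i-1}2,\dots,\tfrac{d_i-1}2 .\tag{3.1}$$
The central summand contributes a simple pole at $s_0$, coming from $\zeta_E$. The omitted local factors have no zeros. So we need only check that no other factor of (3.1) vanishes at $s_0$.

In case (b), the other factors are evaluated at points $\ge\frac32$, where their Euler products converge absolutely.

In case (c) we may take $S=\{\infty\}$. Indeed $\pi_p$ has Langlands parameter $\phi_{\psi_p}$ for all $p$: this is automatic at split primes, and it is Lemma A.4 at the others. A factor evaluated at a point $\ge1$ is nonzero, by the theorem of Jacquet and Shalika.

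Any remaining factor has $d_i>d$, and by hypothesis it is evaluated at an integer $k$ with $\frac{d-d_i}2+1\le k\le0$. The complete $L$-function of $\mu_i$ is nonzero at $k$, by the functional equation. The strings of $\mu_i[d_i]$ avoid the central string, so each weight satisfies $|w|\ge\frac{d+d_i}2$. The gamma factors $\Gamma_{\mathbb C}(k+|w|)$ are thus finite, and $L^S(k,\mu_i)\ne0$.

*The space $W$ is split.* Suppose $\pi$ has minimal level, and let $p$ be inert. The character $\chi_p$ removed above is unramified. In the residual case this holds because $\mathcal I_p$ has a spherical vector, and in the cuspidal case by Lemma A.4. Being trivial on $\mathbb Q_p^\times$, it is trivial. So the twist does not change $\pi_p$, and $W_p$ is split by Lemma A.3.

The space $W$ is also split at infinity and at the split primes. If only one prime remains, the product formula for the discriminant shows that $W$ is split there too. ∎

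## 4. The parameters at minimal level

We now show that the parity hypothesis of Proposition 3.3(c) is automatic in the range of Theorem 1.1.

**Proposition 4.1.** *Let $\pi$ have type $r$ and minimal level, with $r\le2d+1$. Then every string longer than $d$ has length $\equiv d\pmod 2$.*

This will follow from the next lemma, which describes the conjugate symplectic summands.

**Lemma 4.2.** *Let $\pi$ be cohomological of minimal level. Let $\mu[e]$ be a summand of its parameter with $e\not\equiv m\pmod2$.*

1. *The dimension of $\mu$ is even. At every nonsplit $p$ we have $\mu_p\cong\tau\oplus{}^c\tau^\vee$ with $\tau$ unramified.*
2. *The sum of the weights of $\mu$ is even.*
3. *Let $\mu'[e']$ be another summand. If $e'\equiv e\pmod 2$, then $\epsilon(\frac12,\mu\times\mu'^\vee)=1$. Otherwise*
$$\epsilon(\tfrac12,\mu\times\mu'^\vee)=\prod_{w,u}\operatorname{sign}(w-u),$$
*where $w$ and $u$ run over the weights of $\mu$ and $\mu'$.*

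*Proof.* (1) Let $p$ be nonsplit. By Lemma A.4, $\mu_p$ is a sum of unramified characters. These are invariant under conjugation, so the multiset of characters is stable under inversion. As $\mu_p$ is conjugate symplectic, every conjugate orthogonal character has even multiplicity in it.

If $p$ is ramified, both unramified characters of order at most two are trivial on $\mathbb Q_p^\times$, hence conjugate orthogonal. This gives the decomposition at ramified primes. Since some prime ramifies, $\dim\mu$ is even.

If $p$ is inert, the trivial character has even multiplicity. The unramified quadratic character then has even multiplicity as well, because $\dim\mu$ is even.

(2) Let $\omega$ be the central character of $\mu$. By (1) it is trivial at the nonsplit primes. It is unramified at the split primes, because $\pi_p$ has an Iwahori-fixed vector there.

Let $\delta\in E$ be a square root of the discriminant of $E$. It is a unit at every split prime, and it is purely imaginary. Hence
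$$1=\omega(\delta)=\omega_\infty(\delta)=(-1)^{\sum w}.$$

(3) Compute the local root numbers with an additive character of $\mathbb A_E$ trivial on $E+\mathbb A$. A representation $N\oplus{}^cN^\vee$ then has root number $1$ [GGP, §5]. The two factors above a split prime cancel for the same reason. So by (1) the finite places contribute $1$.

At infinity, $(z/\bar z)^a$ has root number $1$ if $a\in\mathbb Z$. If $a\in\frac12+\mathbb Z$, its root number is $\operatorname{sign}(a)$, up to a sign independent of $a$. That sign disappears because $\dim\mu$ is even. ∎

*Proof of Proposition 4.1.* Suppose that $\mu[e]$ is a summand with $e>d$ and $e\not\equiv d\pmod2$. Since $d\equiv m\pmod 2$, Lemma 4.2 applies to it.

Each side of the central string has $r\le2d+1<2e$ elements, so it holds at most one string of length $e$. As $\dim\mu$ is even, $\mu$ has exactly two weights $w>0>w'$. They lie in $\frac12+\mathbb Z$ and have even sum. Therefore $w-w'$ is odd.

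Let $J$ and $J'$ be the two strings of $\mu[e]$. We evaluate both sides of (2.2) for this summand.

On the left, the finite places contribute $1$, by Lemma 4.2(1) and Theorem 2.1(1). We have $a_{J'}-a_J=w-w'$, and $\pi_\infty$ is attached to the central string. So by (2.3) the left side equals
$$(-1)^{e(a_J+a_{J'})}=(-1)^e.$$

On the right, Lemma 4.2(3) shows that a string contributes only if it lies between $J$ and $J'$ and has length $e'\not\equiv e\pmod 2$. Its contribution is then $(-1)^{\min(e,e')}$. Every string between $J$ and $J'$ is shorter than $e$: the central string has length $d$, and any other has length at most $r-e<e$. So each contribution is $(-1)^{e'}$.

If $e$ is odd, all these $e'$ are even, and the right side is $+1$. If $e$ is even, the strings between $J$ and $J'$ have odd total length $w-w'-e$. An odd number of them then have odd length, and the right side is $-1$.

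In both cases the right side is $-(-1)^e$, which contradicts (2.2). ∎

## 5. The Tate classes

### 5.1. The Galois representations

Let $R_\psi$ be the $m$-dimensional $\ell$-adic representation of $\operatorname{Gal}(\overline{\mathbb Q}/E)$ attached to $\psi$, normalized to have Hodge–Tate weights $0,1,\dots,n$. It is a sum of twists of the representations attached to the $\mu_i$. If $\mu[d]$ is the central summand, then $R_\psi(r)$ has a summand $\rho_\mu$ whose Hodge–Tate weights are the weights of $\mu$, up to a common sign. We use two facts.

**(G1)** (Wedhorn [Wed].) There is a number field $F$ such that, for almost all primes $v$ of $F$ of degree one, every eigenvalue of $\operatorname{Frob}_v$ on the $\psi$-part of $H^k(X_K)$ is an eigenvalue of $R_\psi(\operatorname{Frob}_v)$.

This is the congruence relation at split primes. It is proved for the Shimura variety of $\mathrm{GU}(V)$, in which $X_K$ is open and closed at small level. The similitude factor contributes a character of finite order, which is absorbed by the choice of $F$. Depending on conventions, $R_\psi$ may have to be replaced by its conjugate; this does not affect what follows.

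**(G2)** (Hui [Hui].) If $\dim\mu\le6$, then $\rho_\mu$ is irreducible for all but finitely many $\ell$.

### 5.2. The components that contain Tate classes

**Proposition 5.1.** *Let $\pi$ have type $r$, with central summand $\mu[d]$. Let $M$ be the multiplicity space of $\pi_f$ in $H^{2r}(r)$.*

1. *If $\mu$ is a character, then $M$ is one-dimensional and consists of Tate classes.*
2. *If $2\le\dim\mu\le5$ and $\rho_\mu$ is irreducible, then $M$ contains no nonzero Tate class.*

*Proof.* By (2.4), $\dim M=\dim\mu$. By the Hodge–Tate comparison, the Hodge–Tate weights of $M$ are the weights of $\mu$, up to a common sign.

Let $\mathbf H$ be the identity component of the Zariski closure of the Galois image in $\mathrm{GL}(M^{\rm ss})\times\mathrm{GL}(R_\psi(r))$. Choose a maximal torus $\mathbf T\subset\mathbf H$ containing a conjugate of the Hodge–Tate cocharacter.

The inclusion of eigenvalues in (G1) is a Zariski closed condition, so by Chebotarev's theorem it holds on $\mathbf H$. Hence every $\mathbf T$-weight of $M$ is a $\mathbf T$-weight of $R_\psi(r)$. The latter has distinct Hodge–Tate weights, so each of its $\mathbf T$-weights is determined by the corresponding Hodge–Tate weight.

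(1) The unique $\mathbf T$-weight of $M$ is that of $\rho_\mu$, which has finite image. So $\mathbf H$ acts trivially on $M$.

(2) Suppose $M$ contains a nonzero Tate class. Then $0$ is a $\mathbf T$-weight of $M$, and so of $R_\psi(r)$. It belongs to $\rho_\mu$, which contains the Hodge–Tate weight $0$, and it has multiplicity one.

By Clifford's theorem, the irreducible constituents of $\rho_\mu|_{\mathbf H}$ are conjugate under the Galois group. Each of them therefore has a zero weight, so there is only one. Having a zero weight, it factors through the adjoint group. Since its dimension is between $2$ and $5$, it is $\operatorname{Sym}^2$ or $\operatorname{Sym}^4$ for $\mathrm{PGL}_2$, or the standard representation of $\mathrm{SO}_5$.

All three are self-dual, so the weights of $\mu$ are symmetric about $0$. Thus $M$ and $\rho_\mu$ have the same Hodge–Tate weights, and hence the same $\mathbf T$-weights. It follows that $M^{\rm ss}\cong\rho_\mu$ as representations of $\mathbf H$. But $\rho_\mu|_{\mathbf H}$ is irreducible of dimension at least two, whereas $M^{\rm ss}$ contains the trivial representation. This is a contradiction. ∎

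## 6. Putting the steps together

### 6.1. From the ball quotient to its toroidal compactification

At neat level the boundary $D$ of $\overline X$ is a disjoint union of abelian varieties, each isogenous to $(\mathbb C/\mathcal O_E)^{n-1}$. On such a variety $H^{1,1}$ is spanned by divisors and generates every $H^{j,j}$. So all classes of type $(j,j)$ on $D$ are algebraic, and by the Hodge–Tate decomposition so are all Tate classes. The Galois action on $H^\bullet(D)$ is semisimple.

Consider the exact sequence
$$H^{2r-2}(D)(-1)\longrightarrow H^{2r}(\overline X)\longrightarrow H^{2r}(X).$$
It shows that a class of type $(r,r)$, or a Tate class, on $\overline X$ is algebraic as soon as its restriction to $X$ is. The hard Lefschetz theorem then passes from codimension $r$ to codimension $n-r$. It therefore suffices to study $H^{2r}(X_K)$.

If $\pi_f$ occurs in $H^{r,r}$, then $\pi=A(j,j)\otimes\pi_f$ is automorphic for some $j\le r$, and the $\pi_f$-part of $H^{r,r}$ is $\lambda^{r-j}H(\pi)$. By (2.4), multiplication by $\lambda^{r-j}$ also identifies the entire $\pi_f$-parts of $H^{2j}$ and $H^{2r}$. For $j=0$ the space $H(\pi)$ consists of locally constant functions. By Remark 2.3 and induction on $r$, we may thus assume that $\pi$ has type $r$.

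### 6.2. Arbitrary level

*Proof of Theorem 1.3.* If $3r\le n$, then $d>r$. Every string other than the central one has length at most $r$. So the central summand is a character, and all other strings are shorter than $d$.

By Propositions 3.3(b) and 3.1, $H(\pi)$ consists of algebraic classes. Thus $H^{r,r}(\overline X)$ is spanned by algebraic classes, which gives the Hodge conjecture. The Tate conjecture follows, because the space of Tate classes has dimension at most $h^{r,r}$. ∎

### 6.3. Minimal level

*Proof of Theorem 1.1.* Let $\pi$ have type $r$, with $\pi_f^K\ne0$ and central summand $\mu[d]$. Since $r\le2d+1$ and $d\ge2$, each side of the central string holds at most two strings of length $d$. So $\dim\mu\le5$.

Only finitely many $\pi$ occur at level $K$. By (G2), we may exclude finitely many $\ell$ and assume that all the corresponding $\rho_\mu$ are irreducible.

Suppose that the $\pi_f$-part of $H^{2r}(X_K)$ contains a nonzero Tate class. By Proposition 5.1, $\mu$ is a character, and this part equals $H(\pi)^K$. Proposition 4.1 supplies the parity hypothesis of Proposition 3.3(c). So a twist of $\pi$ is a theta lift from a space of dimension $2r$, which is split if only one prime ramifies in $E$. Proposition 3.1 now gives both parts of the theorem. The last assertion holds because algebraic classes are Tate classes. ∎

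## 7. Hodge classes beyond the bound

When $r=2d+2$, there is room for two strings of length $d+1$ on each side of the central string, and the sign obstruction of Chapter 4 disappears. We fill this room using a Siegel modular form whose central $L$-value vanishes.

### 7.1. The parameter

Let $n$, $r$ and $X$ be as in Theorem 1.2. Then $n=5d+3$, $r=2d+2$ and $d\equiv6\pmod{12}$. The stabilizer $K$ of the lattice has minimal level. The variety $X_K$ equals $X$, because $E=\mathbb Q(\sqrt{-3})$ has class number one and $\pm\det K$ is the maximal compact subgroup of $\mathrm U(1)(\mathbb A_f)$.

Let $S_{j,k}$ be the space of cusp forms for $\mathrm{Sp}_4(\mathbb Z)$ of weight $\operatorname{Sym}^j\otimes\det^k$. By Tsushima's dimension formula, $S_{12,6}$ and $S_{12,9}$ are nonzero; see the table in [vdG]. Multiplying a form of the second kind by a power of one of the first shows that $S_{2d,d+3}\ne0$.

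An eigenform in $S_{2d,d+3}$ gives a cuspidal representation $\Pi$ of $\mathrm{GL}_4(\mathbb A)$ that is symplectic and unramified at all primes [CL, §9.1]. Its weights are $\pm(d+\frac12)$ and $\pm(2d+\frac32)$, and its root number is $(-1)^{d+3}=-1$.

Let $\mu$ be the base change of $\Pi$ to $E$. It is conjugate symplectic. It is cuspidal, since an everywhere unramified representation is not isomorphic to its twist by the quadratic character $\chi_E$. Since $L(s,\mu)=L(s,\Pi)L(s,\Pi\otimes\chi_E)$, we have
$$L(\tfrac12,\mu)=0.\tag{7.1}$$
Put
$$\psi=\mu[d+1]\boxplus1[d].$$
Its five strings partition $\{\frac n2,\dots,-\frac n2\}$.

### 7.2. The classes

*Proof of Theorem 1.2.* We first check (2.2) for $\mu[d+1]$; the other condition then follows. The right side is $1$, because $d$ is even. The finite places contribute $1$ on the left, by Theorem 2.1(1).

Put $e=d+1$. The four strings of $\mu[e]$ have $a_J=0,\ e,\ 2e+d,\ 3e+d$, and these numbers have even sum. By (2.3), the condition holds for $\pi_\infty=A(r,r)$ and fails for the other four members of the real packet.

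By Theorem 2.1(2), we obtain a representation $\pi$ of type $r$ with parameter $\psi$ and $\pi_f^K\ne0$. Moreover, the whole $\psi$-part of $H^{2r}(X)$ has type $(r,r)$. It consists of Tate classes, by Proposition 5.1(1). The sum of these parts over all eigenforms in $S_{2d,d+3}$ is stable under $\operatorname{Aut}(\mathbb C)$, so it is spanned by rational Hodge classes.

It remains to show that every Shimura subvariety of codimension $r$ has zero component in $H(\pi)$.

*The representation $\pi$ is cuspidal.* Suppose it is residual, and take $\chi$ and $\sigma$ as in the proof of Proposition 3.3. Comparing Satake parameters and using strong multiplicity one, we find that $\chi=1$ and that $\sigma$ has parameter $\mu[d+1]\boxplus1[d-2]$. It is spherical at all primes.

We saw that $\sigma$ is a theta lift from dimension $2r$ and from no smaller space. By (T1), $L(s,\sigma)$ has a pole at $\frac{d-1}2$. However, the archimedean factor is finite there. The zeta factors contribute a simple pole, and the factors from $\mu$ are entire and include (7.1). So there is no pole, a contradiction.

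*No twist of $\pi$ is a theta lift from dimension $2r$.* Otherwise (T1) and Lemma A.1 would give its $L$-function a pole at $\frac{d+1}2$, where the archimedean factor is finite. For a nontrivial twist, all factors of (3.1) are entire. For the trivial twist, the simple pole is again cancelled by (7.1).

By (T4), every class $(\nu\circ\det)\cdot[Z(T,\varphi_f)]$ therefore has zero component in $H(\pi)$.

*Passing to a single Shimura subvariety.* Let $x\in V^r$ have positive definite Gram matrix $T$. Let $G_x=\mathrm U(x^\perp)$ be its stabilizer. Choose a neat open subgroup $K'\subset K$, and put $K'_x=K'\cap G_x(\mathbb A_f)$. After shrinking $K'$ we may assume $\det K'=\det K'_x$. Let $\varphi_f$ be the characteristic function of $K'x$.

By Witt's theorem, the terms of $Z(T,\varphi_f)$ on the identity component of $X_{K'}$ are indexed by
$$G_x(\mathbb Q)\backslash\big(G_x(\mathbb A_f)\cap G(\mathbb Q)K'\big)/K'_x .$$
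This set is a point, by strong approximation for $\mathrm{SU}(x^\perp)$ and the condition on determinants. So on that component $Z(T,\varphi_f)$ is the Shimura subvariety cut out by $x$.

The characteristic function of the component is a combination of characters $\nu\circ\det$. Hence this subvariety has zero component in $H(\pi)$, and so does its image in $X$. ∎

## Appendix A. Local computations

The arguments here use standard methods. Part (2) of the first lemma is a case of the generation theorem for special cocycles in [BMM].

**Lemma A.1.** *Let $W_\infty$ have signature $(a,b)$, with $a+b$ even and at most $2r$.*

1. *Let $k\ge2r$. Suppose the $\mathrm U(k)$-type $(1^r,0^{k-2r},(-1)^r)$ occurs in the Fock model of $\mathrm U(W_\infty)\times\mathrm U(k)$ or of $\mathrm U(W_\infty)\times\mathrm U(k,1)$. Then $a=b=r$.*
2. *For $\mathrm U(r,r)\times\mathrm U(n,1)$, the $\Lambda$-isotypic part of the Fock model is generated by $\varphi_{r,r}(\Lambda)$ under $\mathfrak u(r,r)$.*

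*Proof.* (1) Put $t=\frac{a-b}2$. By [KV], subtracting $t$ from every entry of the highest weight must leave at most $a$ positive and at most $b$ negative entries. If $t>0$, this forces $b\ge r$ and so $a>r$, which is impossible. The case $t<0$ is symmetric. If $t=0$, it forces $a,b\ge r$.

(2) The Fock model is the polynomial ring in variables $z_{\alpha j},z'_{\alpha j},u_j,u'_j$, with $1\le\alpha\le n$ and $1\le j\le r$. The group $\mathrm U(n)$ acts on $z$ and $z'$ by the standard representation and its dual. The group $\mathrm U(1)$ acts on $u$ and $u'$ with opposite weights.

By [KV], the $\mathrm U(n)$-harmonic polynomials in $z,z'$ contain exactly one copy $\mathcal P$ of $\Lambda$. Its highest weight vector is
$$\det(z_{\alpha j})_{\alpha\le r}\cdot\det(z'_{\alpha j})_{\alpha>n-r}.$$
Up to a scalar, $\varphi_{r,r}=\bigwedge_j\sum_{\alpha,\beta}z_{\alpha j}z'_{\beta j}\,\xi_\alpha\wedge\bar\xi_\beta$, where the $\xi_\alpha$ form the standard basis of $(1,0)$-covectors. Hence $\varphi_{r,r}(\Lambda)=\mathcal P$.

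The $\Lambda$-isotypic part is $\mathcal P\cdot\mathbb C[q_{ij},u_iu'_j]$, where $q_{ij}=\sum_\alpha z_{\alpha i}z'_{\alpha j}$. Multiplication by each $q_{ij}$ or $u_iu'_j$ agrees with the action of an element of $\mathfrak u(r,r)_{\mathbb C}$, up to an operator that lowers the degree. The claim follows by induction on the degree. ∎

The next argument goes back to Jantzen and Mínguez; compare [AM].

**Lemma A.2.** *Let $\sigma$ be an irreducible representation of $\mathrm U(V_0)(\mathbb Q_p)$, and let $\rho=|\cdot|^{-s}$ with $s>0$. Then $\operatorname{Ind}_P^G(\rho\otimes\sigma)$ has a unique irreducible submodule.*

*Proof.* Write $\rho^{(k)}$ for the irreducible representation $\rho\times\dots\times\rho$ of $\mathrm{GL}_k$.

Let $p$ be nonsplit. Choose an embedding $\sigma\hookrightarrow\rho^{(k)}\rtimes\sigma'$ with $\sigma'$ irreducible and $k$ maximal. Then no Jacquet module of $\sigma'$ begins with $\rho$. Since $\rho\ne{}^c\rho^{-1}$, the geometric lemma shows that $\rho^{(k+1)}\otimes\sigma'$ occurs exactly once in the Jacquet module of $\rho^{(k+1)}\rtimes\sigma'$. By Frobenius reciprocity, it occurs in the Jacquet module of every irreducible submodule. So $\rho^{(k+1)}\rtimes\sigma'$ has a unique irreducible submodule, and hence so does its submodule $\rho\rtimes\sigma$.

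If $p$ is split, the induced representation is $\rho\times\sigma\times\rho^{-1}$. Embed $\sigma$ in $\rho^{(k)}\times\sigma'\times(\rho^{-1})^{(l)}$ with $k+l$ maximal, and argue in the same way. ∎

**Lemma A.3.** *Let $p$ be inert and $\pi_p$ unramified. Then $\pi_p$ does not occur in the Weil representation for a nonsplit space $W_p$ of even dimension at most $m$.*

*Proof.* Put $k=\lfloor m/2\rfloor$. Let $Y\subset V_p$ be an isotropic subspace of dimension $k$, with stabilizer $Q$. Then $\pi_p$ is a quotient of $\operatorname{Ind}_Q^G\rho$ for some unramified principal series $\rho$ of $\mathrm{GL}(Y)$.

The Weil representation for the split space of dimension $2k$ is $\mathcal S(V_p^k)$. Restrict functions to $Y^k\cong M_k(E_p)$ and apply the Godement–Jacquet integral for $\rho$, divided by its $L$-factor. By Frobenius reciprocity this gives a map $\mathcal S(V_p^k)\to\operatorname{Ind}_Q^G\rho$. It sends the characteristic function of the standard lattice to the spherical vector.

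So $\pi_p$ occurs in the split tower in dimension $2k\le m$. By the conservation relation [SZ], the first occurrences in the two even towers add up to $2m+2$. ∎

**Lemma A.4.** *Let $\pi$ be cohomological of minimal level, and let $p$ be nonsplit. Then each $\mu_{i,p}$ is a sum of unramified characters, and $\pi_p$ has Langlands parameter $\phi_{\psi_p}$.*

*Proof.* The representation $\pi_p$ is the $K_p$-spherical constituent of an unramified principal series. For our groups $K_p$, the Gindikin–Karpelevich factors do not vanish in the positive chamber. Hence the Langlands parameter $\phi$ of $\pi_p$ factors through the torus, and it is a sum of unramified characters.

The $\mu_{i,p}$ are tempered [Car]. Every member of an Arthur packet has the same infinitesimal character as $\phi_{\psi_p}$, and its Langlands exponents are bounded by those of $\phi_{\psi_p}$. These are results of Mœglin [Mœ]; for unitary groups they follow by expanding the character identities of [Mok] in standard modules.

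The first statement shows that $\psi_p$ is a sum of terms $\chi\otimes S_a\otimes S_b$ with $\chi$ unramified and unitary. Here $S_a$ and $S_b$ are the irreducible representations of the Deligne and Arthur copies of $\mathrm{SL}_2$ of dimensions $a$ and $b$.

Let $i$ run from $\frac{1-a}2$ to $\frac{a-1}2$, and $j$ from $\frac{1-b}2$ to $\frac{b-1}2$. Such a term contributes $\sum_{i,j}(i+j)^2=\sum_{i,j}(i^2+j^2)$ to the squared norm of the exponents of $\phi$. It contributes only $\sum_{i,j}j^2$ to that of $\phi_{\psi_p}$. The second statement therefore forces $a=1$ in every term, and then $\phi=\phi_{\psi_p}$. ∎

## Bibliography

[AMR] N. Arancibia, C. Mœglin, D. Renard, *Paquets d'Arthur des groupes classiques et unitaires*, Ann. Fac. Sci. Toulouse 27 (2018).

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-parameters of classical groups*, arXiv:2410.13504.

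[AM] H. Atobe, A. Mínguez, *The explicit Zelevinsky–Aubert duality*, Compos. Math. 159 (2023).

[BLMM] N. Bergeron, Z. Li, J. Millson, C. Mœglin, *The Noether–Lefschetz conjecture and generalizations*, Invent. Math. 208 (2017).

[BMM] N. Bergeron, J. Millson, C. Mœglin, *The Hodge conjecture and arithmetic quotients of complex balls*, Acta Math. 216 (2016).

[BR] D. Blasius, J. Rogawski, *Tate classes and arithmetic quotients of the two-ball*, in: The zeta functions of Picard modular surfaces, CRM, 1992.

[BC] A. Borel, W. Casselman, *$L^2$-cohomology of locally symmetric manifolds of finite volume*, Duke Math. J. 50 (1983).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[Car] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012).

[CGHL] S. Casalaina-Martin, S. Grushevsky, K. Hulek, R. Laza, *Cohomology of the moduli space of cubic threefolds and its smooth models*, arXiv:1904.08728.

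[CZ1] R. Chen, J. Zou, *Arthur's multiplicity formula for even orthogonal and unitary groups*, arXiv:2103.07956.

[CZ2] R. Chen, J. Zou, *Theta correspondence and Arthur packets: on the Adams conjecture*, preprint, 2021.

[CL] G. Chenevier, J. Lannes, *Automorphic forms and even unimodular lattices*, Springer, 2019.

[Cl] L. Clozel, *Motifs et formes automorphes*, in: Automorphic forms, Shimura varieties, and L-functions I, Academic Press, 1990.

[Cos] M. Cossutta, *Theta lifting for some cohomologically induced representations*, preprint, 2009.

[GGP] W. T. Gan, B. Gross, D. Prasad, *Symplectic local root numbers, central critical L-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

[vdG] G. van der Geer, *Siegel modular forms and their applications*, in: The 1-2-3 of modular forms, Springer, 2008.

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

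[HZ] M. Harris, S. Zucker, *Boundary cohomology of Shimura varieties III*, Mém. Soc. Math. Fr. 85 (2001).

[Hui] C. Y. Hui, *Monodromy of subrepresentations and irreducibility of low degree automorphic Galois representations*, J. Lond. Math. Soc. 108 (2023).

[Ich] A. Ichino, *A regularized Siegel–Weil formula for unitary groups*, Math. Z. 247 (2004).

[JW] D. Jiang, C. Wu, *On $(\chi,b)$-factors of cuspidal automorphic representations of unitary groups I*, J. Number Theory 161 (2016).

[KV] M. Kashiwara, M. Vergne, *On the Segal–Shale–Weil representations and harmonic polynomials*, Invent. Math. 44 (1978).

[KM] S. Kudla, J. Millson, *Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables*, Publ. Math. IHÉS 71 (1990).

[Li] J.-S. Li, *Theta lifting for unitary representations with nonzero cohomology*, Duke Math. J. 61 (1990).

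[Mœ] C. Mœglin, *Comparaison des paramètres de Langlands et des exposants à l'intérieur d'un paquet d'Arthur*, J. Lie Theory 19 (2009).

[MR] C. Mœglin, D. Renard, *Sur les paquets d'Arthur des groupes unitaires et quelques conséquences pour les groupes classiques non quasi-déployés*, Pacific J. Math. 299 (2019).

[Mok] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. Amer. Math. Soc. 235 (2015).

[Nek] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. Éc. Norm. Supér. 51 (2018).

[Ra] S. Rallis, *On the Howe duality conjecture*, Compos. Math. 51 (1984).

[SZ] B. Sun, C.-B. Zhu, *Conservation relations for local theta correspondence*, J. Amer. Math. Soc. 28 (2015).

[Wed] T. Wedhorn, *Congruence relations on some Shimura varieties*, J. Reine Angew. Math. 524 (2000).

[We] A. Weil, *Sur la formule de Siegel dans la théorie des groupes classiques*, Acta Math. 113 (1965).

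[Wu] C. Wu, *Irreducibility of theta lifting for unitary groups*, J. Number Theory 133 (2013).

[Ya] S. Yamana, *L-functions and theta correspondences*, Invent. Math. 196 (2014).

[Zu] S. Zucker, *$L_2$ cohomology of warped products and arithmetic groups*, Invent. Math. 70 (1982).
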